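\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{deff}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\sgc}{\operatorname{sgc}}
\newcommand{\SG}{\operatorname{SGCC}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\mt}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The graded classification of Leavitt path algebras of finite graphs}
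\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The graded Grothendieck group is not a complete invariant for Leavitt path algebras. We determine exactly what it misses, for every finite graph and every field. An order isomorphism of graded Grothendieck groups comes from a graded Morita equivalence if and only if its sign-gyration class, an element of an explicit finite group, vanishes on each strongly connected component. We deduce that graded isomorphism of Leavitt path algebras of finite graphs is decidable and does not depend on the field. For graphs without sinks, the same theorem classifies arbitrary shifts of finite type, reducible or not, and shows that their conjugacy problem is decidable.
\end{abstract}

\maketitle

\section{Introduction}

The Leavitt path algebra $\LL_K(E)$ of a graph $E$ over a field $K$ is $\Z$-graded by the length of paths. In \cite{H1}, Hazrat showed that for finite $E$ it is strongly graded exactly when $E$ has no sinks, and he classified the algebras of acyclic graphs and multi-headed comets up to graded isomorphism. This led to his Graded Classification Conjecture \cite{H2}, which predicts that the pointed ordered module $K_0^{\gr}(\LL_K(E))$ is a complete invariant. The conjecture was proved for polycephaly graphs \cite{H2}, for graphs with disjoint cycles \cite{Vas}, and, up to a twist, for graphs without sinks and sources \cite{AP}.

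Recently Bilich and Dor-On \cite{BD} proved that, for finite graphs without sinks and sources, graded Morita equivalence amounts to strong shift equivalence of the adjacency matrices. By the examples of Kim and Roush \cite{KR2,KR4}, the conjecture is therefore false. Moreover, the graded classification problem contains Williams' problem \cite{Wi} of deciding whether two shifts of finite type are conjugate, which is recorded as open in \cite{BD}.

In this paper we solve the graded classification problem for all finite graphs. To each strongly connected component $C$ we attach a finite abelian group $\OO(C)$, built from the lengths which do not occur among its periodic orbits. An order isomorphism $\varphi$ of graded Grothendieck groups induces an isomorphism $\varphi_C$ for each component. The sign-gyration invariant of Kim, Roush and Wagoner \cite{KRW} then gives a class $\ob(\varphi_C)\in\OO(C)$ (Definition~\ref{obs}). We show that there is no other obstruction, either inside the components or in the way they are connected.

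\begin{theorem}\label{main}
Let $E$ and $F$ be finite graphs, $K$ a field, and $\varphi:K_0^{\gr}(\LL_K(E))\to K_0^{\gr}(\LL_K(F))$ an isomorphism of ordered $\Z[t^{\pm1}]$-modules. The following are equivalent.
\begin{enumerate}[\upshape(1)]
\item $\varphi$ is induced by a graded Morita equivalence.
\item $\varphi$ is induced by a strong shift equivalence, after tails are added to the sinks.
\item $\ob(\varphi_C)=0$ for every component $C$ of $E$.
\end{enumerate}
Furthermore, $\varphi$ is induced by a graded isomorphism if and only if these conditions hold and $\varphi[\LL_K(E)]=[\LL_K(F)]$.
\end{theorem}

\begin{theorem}\label{decide}
There are algorithms which decide
\begin{enumerate}[\upshape(1)]
\item whether two finite graphs have graded isomorphic Leavitt path algebras;
\item whether two finite graphs without sinks have graded Morita equivalent Leavitt path algebras;
\item whether two arbitrary shifts of finite type are conjugate.
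\end{enumerate}
\end{theorem}

The proof has two parts. In Section~\ref{red} we reduce to a single component. The idea that reducible shifts are controlled by their components and by the ranges of their dimension representations goes back to Kim and Roush \cite{KR2,KR3}. Our reduction rests on a cancellation lemma for dimension groups, related to the separativity of graph monoids \cite{AMP}, and it treats sinks, cycles and periodic components uniformly.

Sections~\ref{poly}--\ref{prim} deal with one component. We present two shifts by polynomial matrices which are exponentially close and which have a large reserve of positivity. A class in $K_2(\Z[t]/t^m)$ then decides whether they can be joined by small elementary operations, and the reserve turns these operations into conjugacies. Polynomial moves come from \cite{BW}, the strategy of making an algebraic equivalence positive from \cite{Bo,BKR}, and the use of $K_2$ from \cite{Wa2}. Removing loops in order of length is Lazard elimination, used for shifts in \cite{KOR,BBG}. The implication $(1)\Rightarrow(3)$ is the argument of \cite{BD}, with the induced map recorded. The algorithms rest on \cite{GS}, as does the decidability of shift equivalence \cite{KR1}.

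\section{Preliminaries}

Isomorphisms and equivalences of algebras are $K$-linear. We write $\N=\{0,1,\dots\}$, $\R=\Z[t]$ and $\R_m=\R/t^m\R$. Inequalities between polynomials or series are coefficientwise. An \emph{order isomorphism} of $\Z[t^{\pm1}]$-modules is always a module isomorphism.

\subsection{Graphs and dimension modules}
Attaching an infinite tail to each sink of a finite graph $E$ does not change the graded Morita class of $\LL_K(E)$. The adjacency matrix $A$ is then row-finite and has no zero rows. Let $M_E=M_A$ be the $\Z[t^{\pm1}]$-module with generators $[v]$ and relations $[v]=t\sum_wA_{vw}[w]$, ordered by the cone which the $t^n[v]$ generate.

We recall some standard facts \cite{AAS,AHLS,H3}. The group $M_E$ is a dimension group and equals $K_0^{\gr}(\LL_K(E))$. Finitely generated graded projective modules are determined by their classes. Graded ideals correspond to $t$-invariant order ideals.

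A \emph{component} is a strongly connected component with at least one edge. The join-irreducible invariant ideals are those generated by one component $C$ or by one sink. The quotient of such an ideal by its largest proper invariant ideal is $M_C$ or $\Z[t^{\pm1}]$, respectively. So an order isomorphism $\varphi:M_E\to M_F$ gives a bijection $C\mapsto C'$ of components and order isomorphisms $\varphi_C:M_C\to M_{C'}$.

An \emph{elementary equivalence} $A=RS$, $B=SR$ induces the isomorphism $M_A\to M_B$, $x\mapsto xR$. An isomorphism is \emph{geometric} if it is a composite of such maps and their inverses, for row-finite matrices over $\N$ without zero rows. This is the meaning of Theorem~\ref{main}(2). Multiplication by $t$ is geometric.

A geometric isomorphism is induced by a graded Morita equivalence. Indeed, give the edges of $R$ degree $0$ and those of $S$ degree $1$. The algebra of the resulting bipartite graph has $\LL_K(A)$ and $\LL_K(B)$ as full graded corners. Chains of finite matrices give exactly the isomorphisms induced by conjugacies of the edge shifts $X_A\to X_B$ \cite{Wi,LM}.

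\subsection{Sign-gyration classes}
Let $\pi$ be a shift-commuting bijection between the periodic points of $X_A$ and $X_B$. Order the orbits of each length and choose a point on each, by the lexicographic rules of \cite{KRW}. On orbits of length $n$, the map $\pi$ is then given by a permutation, of parity $\mathrm{OS}_n$, and by rotations, of sum $\mathrm{GY}_n\in\Z/n$. Following Boyle and Krieger, put
\[\SG_n(\pi)=\mathrm{GY}_n+\frac n2\sum_{j\ge1,\ 2^j\mid n}\mathrm{OS}_{n/2^j}\in\Z/n .\]

\begin{theorem}[{\cite{KRW,Wa1}; see \cite[\S\S2--6]{KR4}}]\label{krw}
Let $A,B$ be finite square integer matrices. Every module isomorphism $\varphi:M_A\to M_B$ is induced by a chain of elementary equivalences over $\Z$. There are explicit functions $\sgc_n(R,S)\in\Z/n$, depending only on $R$ and $S$ modulo $n(2n)!$, whose signed sum $\sgc_n(\varphi)$ along the chain depends only on $\varphi$. If $A,B\ge0$ and $\varphi$ is induced by a conjugacy $\pi$, then $\sgc_n(\varphi)=\SG_n(\pi)$.
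\end{theorem}

Put $\delta_n(\varphi,\pi)=\sgc_n(\varphi)-\SG_n(\pi)$. This \emph{defect} is additive under composition and vanishes on conjugacies.

In this paper \emph{primitive} means strongly connected, aperiodic and not a single loop.

\begin{deff}\label{obs}
For primitive $A$, let $\OO(A)$ be the quotient of $\prod_{n\ge2}\Z/n$ by the subgroup of all $(\SG_n(\pi))_n$, where $\pi$ runs through the shift-commuting permutations of the periodic points of $X_A$. Let $\ob(\varphi)\in\OO(A)$ be the class of $(\sgc_n(\varphi))_n$.

If a component $C$ is a cycle, put $\OO(C)=0$. Otherwise let $p$ be its period, and let $C_0$ be the primitive matrix of paths of length $p$ within one cyclic class. Put $\OO(C)=\OO(C_0)$, and define $\ob(\varphi_C)$ by restricting $\varphi_C$ to the summand $M_{C_0}$ of $M_C=\bigoplus_{j<p}t^jM_{C_0}$.
\end{deff}

Rotating one orbit shows that $\OO(A)$ is a quotient of $\bigoplus\Z/n$, summed over the finitely many $n$ which are not orbit lengths. So it is a computable finite group, depending only on $\det(I-tA)$. We have $\ob(\varphi)=0$ if and only if all $\delta_n(\varphi,\pi)$ vanish for some $\pi$.

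Since $X_C$ is the tower of height $p$ over $X_{C_0}$, the map $\varphi_C$ is induced by a conjugacy if and only if its restriction is. Order isomorphisms between the modules of cycles are always induced by conjugacies.

\subsection{Elementary matrices}\label{kfacts}
Let $E_k(t^m\R)$ be the group generated by the $e_{ij}(a)$ with $a\in t^m\R$, and let $E_k(\R,t^m)$ be its normal closure in $E_k(\R)$. We omit $k$ for the stable groups. We use the following facts.
\begin{enumerate}[(K1)]
\item $\SL(\R)=E(\R)$. For $k\ge5$ we have $\SL_k(\R)\cap E(\R,t^m)=E_k(\R,t^m)$ and $E_k(\R,t^{2m})\subseteq E_k(t^m\R)$ \cite{BMS,Vs}.
\item Over a commutative ring, the kernel of $\St_k\to E_k$ is central for $k\ge4$ \cite{vdK}.
\item For $n\ge2$, the kernel of $K_2(\R_n)\to K_2(\R_{n-1})$ is generated by $[x_{21}(t^{n-1}),x_{12}(-t)]$.
\end{enumerate}
For (K3), the kernel is generated by the Dennis--Stein symbols $\langle a,b\rangle$ with $a\in\Z t^{n-1}$ \cite[III.5.11]{We}. These are additive in $a$, and $\langle a,1\rangle=1$. For $j\ge2$ we have $\langle a,t^j\rangle=\langle at,t^{j-1}\rangle\langle at^{j-1},t\rangle=1$. Modulo $\langle t^{n-1},t\rangle$ they are therefore additive in $b$, and hence trivial. This last symbol is the stated commutator or its inverse.

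\section{Reduction to the components}\label{red}

Let $\alpha$ be an order automorphism of a dimension group $G$. A \emph{transfer} of weight $w$ replaces $c_0+w$ by $c_0+\alpha w$, where $c_0,w\ge0$. Its reverse has weight $-w$. If a chain of transfers and their reverses leads from $c$ to $c'$ with total weight $x$, then $c-c'=(1-\alpha)x$.

Call $(G,\alpha)$ \emph{basic} if $G=\bigoplus_j\alpha^jG_0$, with $j$ running through $\Z$ or $\Z/p$, where $G_0$ is either $\Z$ or is strictly ordered by a homomorphism to $\mathbb R$ with dense image.

\begin{lemma}\label{transfer}
Suppose $G$ has a finite chain of $\alpha$-invariant order ideals with basic quotients. Let each of $c,c'\in G^+$ generate $G$ as an invariant order ideal, and let $c-c'=(1-\alpha)x$. Then there is a chain from $c$ to $c'$ of total weight $x$.
\end{lemma}
\begin{proof}
First let $G$ be basic with $G_0=\Z$. In coordinates, $c_j-c'_j=x_j-x_{j-1}$. If $x\neq0$, we may interchange $c$ and $c'$ and assume that some $x_j$ is positive. Either some $j$ has $x_j>\max(0,x_{j-1})$, or $x$ is a positive constant. In both cases there is a $j$ with $x_j>0$ and $c_j>0$. Transferring one unit from $j$ lowers $\sum|x_j|$, and we finish by induction.

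Next let $G$ be basic of the dense type. Let $T$ be $\Z/p$, or a long finite interval in $\Z$. By transferring small pieces we may assume that $c$ and $c'$ are strictly positive in each coordinate of $T$, and that $c,c',x,\alpha x$ are supported in $T$. Choose $0=y_0,\dots,y_n=x$, with $y_i$ and $\alpha y_i$ supported in $T$, whose real coordinates follow the segment from $0$ to $x$ closely and in small steps. The coordinates in $T$ of $c-(1-\alpha)y_i$ then have a positive lower bound independent of the step size. Write $y_{i+1}-y_i=w-w'$ with $w,w'$ small and positive. Transfer $w$, and then transfer $w'$ in reverse.

In general, let $I$ be the first ideal of the chain. By induction there is a chain in $G/I$ with the required weight. It lifts to a chain starting at $c$, because decompositions of positive elements lift by Riesz refinement. Transfers do not change the invariant ideal generated. So we may assume that $x\in I$.

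Refinement now gives $c=c_0+y$ and $c'=c_0+y'$ with $c_0\ge0$ and $y,y'\in I^+$. If $y$ or $y'$ is zero, then $c_0$ generates $G$. In that case $c_0$ dominates a nonzero element of $I^+$, by Riesz decomposition, and we move that element into both $y$ and $y'$. So we may assume $y,y'\ne0$, and the basic case applies to them.
\end{proof}

\begin{theorem}\label{reduction}
Let $E,F$ be finite graphs and $\varphi:M_E\to M_F$ an order isomorphism. If every $\varphi_C$ is induced by a conjugacy, then $\varphi$ is geometric. If there are no sinks, then $\varphi$ is induced by a conjugacy.
\end{theorem}
\begin{proof}
We use induction on the number of components. All matrices below are finite when there are no sinks. Deleting a source is an elementary equivalence, so assume that the only sources are initial vertices of tails. If there are no components, the graphs are disjoint unions of tails. Then $\varphi$ permutes the summands $\Z[t^{\pm1}]$ and multiplies them by powers of $t$, so it is geometric.

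Otherwise some component $C$ receives no edges from outside. The adjacency matrix is $\mt AX0L$, where $A$ is the $k\times k$ matrix of $C$. The same holds for $C'$ in $F$, and $\varphi$ restricts to an isomorphism $\varphi_L:M_L\to M_{L'}$. This is geometric by induction.

Let $H=M_L^k$, with the positive endomorphism $\alpha=tA$. For $c\in H^+$, let $M(c)$ be obtained from $M_L$ by adjoining a column $a$ of $k$ generators with $a=\alpha a+c$. Writing $c=t^nX$ with $X$ over $\N$, and rescaling $a$, identifies $M(c)$ with the module of $\mt AX0L$. We use three elementary equivalences:
\begin{align}
\mt AX0{RS}=\mt I00R\mt AX0S&\ \longrightarrow\ \mt A{XR}0{SR},\label{e1}\\
\mt{RS}X0L=\mt RX0L\mt S00I&\ \longrightarrow\ \mt{SR}{SX}0L,\label{e2}\\
\mt A{X+WL}0L=\mt IW0I\mt AX0L&\ \longrightarrow\ \mt A{X+AW}0L.\label{e3}
\end{align}
By \eqref{e1} with $(R,S)=(L,I)$, the different models of $M(c)$ are identified geometrically. The map $M(c)\to M(tc)$ which fixes $a$ and multiplies $M_L$ by $t$ is geometric too: in suitable models it is multiplication by $t$.

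The equivalence $(S,R)$ is inverse to $(R,S)$ up to a factor $t$. So \eqref{e1} and \eqref{e2} lift $\varphi_L$ and $\varphi_C$ to a geometric isomorphism out of $M_E$. We may therefore assume that $\varphi:M(c)\to M(c')$ is the identity on $M_L$ and on the quotient. Thus
\[\varphi(a)=a'+x,\qquad x\in H,\qquad c-c'=(1-\alpha)x.\]
By \eqref{e3}, a transfer of weight $w$ in $H$ gives the geometric isomorphism $a\mapsto a'+w$. It suffices to find a chain in $H$ from $c$ to $c'$ of total weight $x$.

Put $\Sigma_n=1+\alpha+\dots+\alpha^{n-1}$. The columns $a'+x$ and $a-x$ are positive. Expanding them far enough gives $\Sigma_nc'+x\ge0$ and $\Sigma_nc-x\ge0$ for large $n$. Also $\Sigma_nc-x=\Sigma_nc'-\alpha^nx$. Hence
\[x\ge-\Sigma_nc',\qquad \alpha^nx\le\Sigma_nc'.\]
Pass to $G=\varinjlim(H,\alpha)$, where $\alpha$ is invertible. There $x$, and hence $c$, lies in the invariant ideal $G'$ generated by $c'$. By symmetry $c$ also generates $G'$.

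As an ordered group, $G=M_{A^T}\otimes_\Z M_L$. So $G$ has a finite chain of invariant ideals with quotients $M_{A^T}\otimes_\Z M_B$, where $B$ is a component or a tail. Each quotient is a direct sum of copies of $\Z$ or of dimension groups of primitive matrices, permuted by $\alpha$ with finitely many orbits. The chain therefore refines to one with basic quotients, and $G'$ inherits such a chain.

Lemma~\ref{transfer} gives a chain in $G'$. For large $n$ it comes from a chain in $H$ from $\alpha^nc$ to $\alpha^nc'$, of weight $\alpha^nx$. Precede it by $c\to\alpha c\to\dots\to\alpha^nc$, and follow it by the reverse chain for $c'$. The total weight is $\alpha^nx+\Sigma_n(c-c')=x$.
\end{proof}

\section{Polynomial presentations}\label{poly}

A \emph{presentation} is a finite square matrix $P$ over $t\N[t]$, viewed as a graph whose edges have positive degrees. Subdividing an edge of degree $a$ into $a$ edges gives a shift $X_P$, with zeta function $1/\det(I-P)$. Its dimension module $M_P$ is the free $\R$-module on the vertices modulo the rows of $I-P$, and $t$ acts invertibly on it. The generator $[i]$ is the class of a set of points with a fixed past arriving at $i$ at time $0$. We define $M_P$ in the same way for any square matrix over $t\R$.

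The following moves are recodings of paths. They give conjugacies with the indicated effect on generators (compare \cite{BW}).
\begin{itemize}
\item[$\circ$] \emph{Forward expansion} of an edge $e:i\to j$ of degree $a$, with $i\ne j$, replaces $e$ by all paths $ef$. It multiplies $I-P$ on the left by $e_{ij}(t^a)$ and keeps the generators.
\item[$\circ$] \emph{Backward expansion} replaces $e$ by all paths $fe$. It multiplies $I-P$ on the right by $e_{ij}(t^a)$, and the old $[i]$ becomes $[i]+t^a[j]$.
\item[$\circ$] \emph{In-splitting} redirects some edges entering $v$ to a new vertex $z$, and then gives $z$ the same row as $v$. Here $[z]=[v]$.
\item[$\circ$] \emph{Subdivision} replaces a part $t^ar$ of a row by one edge of degree $a$ to a new vertex with row $r$. There is a transposed version.
\item[$\circ$] \emph{Delay} at $z$ divides row $z$ by $t$ and multiplies column $z$ by $t$. The old $[z]$ becomes $t[z]$.
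\end{itemize}

\begin{lemma}\label{block}
If $P,Q$ are presentations and $I-Q=\mt IY0I(I-P)$ with $Y$ over $\R$, then the resulting isomorphism $M_P\to M_Q$ is induced by a conjugacy. The same holds for block column operations.
\end{lemma}
\begin{proof}
Fix $L>\deg Y$. Expand forwards, in increasing order of degree, all edges of degree less than $L$ from the first block to the second. This multiplies $I-P$ by $\mt I{Y_P}0I$, where $Y_P$ is the unique matrix of degree less than $L$ with $P_{12}\equiv Y_P(I-P_{22})\pmod{t^L}$. By uniqueness $Y_Q=Y_P-Y$. So $P$ and $Q$ expand to the same presentation.
\end{proof}

For primitive $P$ of entropy $\log\lambda$, Perron--Frobenius theory gives
\[(I-P)^{-1}=\frac{\omega\eta}{1-\lambda t}+(\text{a function holomorphic near }|t|\le1/\lambda),\]
with a positive column $\omega$ and a positive row $\eta$. The functional $\tau(x)=x(1/\lambda)\omega$ on $M_P$ is preserved, up to a positive scalar, by order isomorphisms.

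For a row $x$ over $\R$, let $q$ be the part of $x(I-P)^{-1}$ of degree less than $L$. Put $x^{[L]}=x-q(I-P)$. Then $x^{[L]}$ has the same class as $x$, and $x^{[L]}(I-P)^{-1}$ is the remaining part of $x(I-P)^{-1}$.

\begin{lemma}\label{trunc}
If $\tau(x)>0$, then $x^{[L]}$ is nonzero and nonnegative for large $L$. The same holds for columns.
\end{lemma}
\begin{proof}
For $L>\deg x$, the row $x^{[L]}$ is the part of $qP$ of degree at least $L$. This involves only coefficients of $q$ of degree at least $L-\deg P$, and these are positive for large $L$.
\end{proof}

The next lemma provides the reserve of positivity. Fix a primitive $1\times1$ presentation $g$, and let $0<\rho<1$ satisfy $g(\rho)=1$. Let $T=\mt grcZ$ be a matrix over $t\R$, with first vertex $u$. Call $T$ \emph{admissible} if all entries of $r(\rho)$ and $c(\rho)$ are positive and
\[F(T):=Z+\frac{cr}{1-g}\ge0 .\]

\begin{lemma}\label{reserve}
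Suppose two presentations are joined by a chain of admissible matrices. Suppose each step multiplies $I-T$ by some $e_{ij}(a)$, either on the left with $i\ne u$ or on the right with $j\neq u$. Then the resulting isomorphism is induced by a conjugacy.
\end{lemma}
\begin{proof}
Take $L$ large for the whole chain. For each $T$ in it, let $p$ and $q$ be the parts of degree less than $L$ of $c/(1-g)$ and $r/(1-g)$. Define $T'$ by $I-T'=\mt10pI(I-T)\mt1q0I$. Its off-diagonal blocks $c'=c^{[L]}$ and $r'=r^{[L]}$ are nonnegative, by Lemma~\ref{trunc} applied to each entry. Its last block is
\[Z'=F(T)-\frac{c'r'}{1-g}=Z+pr+c'q .\]
In degrees below $2L$ this agrees with $F(T)$. In the other degrees only $c'q$ contributes, through coefficients of $q$ of degree above $L-\deg g$, which are positive. So $T'$ is a presentation.

For consecutive members of the chain, the matrices $I-T'$ differ in one row by a combination of the other rows, or likewise in one column. So Lemma~\ref{block} applies. If $T$ is itself a presentation, then $p\ge0$, and two applications of Lemma~\ref{block} lead from $T$ to $T'$.
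\end{proof}

\section{Elementary matrices near the identity}

Fix $0<\rho<1$. Put $\|\sum a_nt^n\|=\sum|a_n|\rho^n$, and let the norm of a matrix be the sum of the norms of its entries. Let $\W\subset\W_{\mathbb R}$ be the rings of integer and real power series of finite norm. Implied constants in this section depend only on $\rho$, unless stated otherwise.

An element $a\in\W$ with $\|a\|\le\rho^n$ is divisible by $t^n$. Taking out a suitable power of $t$, we see that
\begin{equation}\label{sqrt}
\text{if }\|a\|\le1,\text{ then }a=bc\text{ with }\|b\|,\|c\|=O(\|a\|^{1/2}).
\end{equation}
The factors are polynomials if $a$ is. Call $U\in E_k(\R)$ \emph{$\delta$-connected} if it is a product of elementary matrices over $\R$ all of whose initial subproducts lie within $\delta$ of $I$.

\begin{proposition}\label{small}
There is a constant $C=C(\rho)$ with the following property. Let $k\ge5$ and $\delta=Ck^2\rho^{m/2}<1$. Then every $U\in E_k(t^m\R)$ with $\|U-I\|\le\rho^m$ is $\delta$-connected.
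\end{proposition}
\begin{proof}
An \emph{$\varepsilon$-word} is a word in the generators $x_{ij}(a)$ of $\St_k(\W)$ with $\sum\|a\|\le\varepsilon$.

\emph{Step 1. If $Y\in\SL_k(\W)$ and $\|Y-I\|\le\eta$, with $\eta$ small, then $Y$ is the value of an $O(k\sqrt\eta)$-word.} Successive approximation factors $Y$ into a lower unitriangular, a diagonal and an upper unitriangular matrix over $\W$, each within $2\eta$ of $I$. The triangular factors are values of $2\eta$-words. The diagonal factor is a product of $k-1$ matrices $\operatorname{diag}(v,v^{-1})$ with $\|v-1\|=O(\eta)$. Write $v=1+bc$ by \eqref{sqrt}, and use
\[\operatorname{diag}(v,v^{-1})=e_{12}(b)\,e_{21}(c)\,e_{12}(-b/v)\,e_{21}(-cv).\]

Let $G$ and $\Gamma$ be the subgroups of $\SL_k(\W_{\mathbb R})$ and $\SL_k(\W)$ consisting of the matrices congruent to $I$ modulo $t^m$.

\emph{Step 2. For each $Y\in G$ there is $H\in G$ with $YH\in\Gamma$ and $\|H-I\|=O(k^2\rho^m)$.} Choose a basis of $\mathfrak{sl}_k(\Z)$ of square-zero matrices $B$: the off-diagonal matrix units, and the blocks $\mt11{-1}{-1}$ along the diagonal. If a member of $G$ is integral modulo $t^n$, its $n$th coefficient has integer trace, since its determinant is $1$. Multiplying by $\prod_B(I+s_Bt^nB)$, with suitable $s_B\in[0,1]$, makes it integral modulo $t^{n+1}$. Let $H$ be the product of these corrections over all $n\ge m$.

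\emph{Step 3.} Call $Y,Y'\in\Gamma$ \emph{adjacent} if $Y^{-1}Y'$ and its inverse lie within $\eta=C_1k^2\rho^m$ of $I$, where $C_1$ is a large constant. By Step 1, $Y^{-1}Y'$ is then the value of an $\varepsilon$-word, where $\varepsilon=O(k^2\rho^{m/2})$. Let $D\subseteq\St_k(\W)$ be generated by the $3\varepsilon$-words of value $I$. It is central by (K2). The class $\sigma(Y,Y')\in\St_k(\W)/D$ of an $\varepsilon$-word for $Y^{-1}Y'$ is well defined. For pairwise adjacent matrices, $\sigma(Y,Y')\sigma(Y',Y'')=\sigma(Y,Y'')$.

Write $U$ as the value of a word $w$ in letters $x_{ij}(\pm t^n)$ with $n\ge m$. Join its consecutive initial subproducts by segments, and return from $U$ to $I$ along $U(st)$, $1\ge s\ge0$. This is a loop in $G$. The substitution $t\mapsto st$ contracts $G$, so the loop bounds a disc.

Triangulate the disc finely. Move each interior vertex into $\Gamma$ by Step 2, and move each boundary vertex to the start of the arc on which it lies. The vertices of every triangle become pairwise adjacent. Hence the product of the $\sigma$'s around the boundary is trivial. That is,
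\begin{equation}\label{word}
w=w_1\cdots w_s\,w_0\quad\text{in }\St_k(\W),
\end{equation}
where all $w_i$ are $3\varepsilon$-words and $w_1,\dots,w_s$ have value $I$.

\emph{Step 4.} It remains to pass from series to polynomials. Let $\mathcal N$ be the group of sequences in $E_k(\R)$ which, for each $\delta'>0$, are eventually $\delta'$-connected.

Every sequence $e_{ij}(a_n)$ with $\|a_n\|$ bounded normalizes $\mathcal N$. Indeed, the factors of a $\delta'$-connected product have entries of norm $O(\delta')$. The conjugate of such a factor is a product of at most eight elementary matrices with entries of norm $O(\sqrt{\delta'})$, with constants depending on the bound. For a factor $e_{ji}(bc)$, one sees this by writing it as $[e_{jl}(b),e_{li}(c)]$ and using \eqref{sqrt}.

Let $a^{(n)}$ be the truncation of $a$ at degree $n$. Truncation is additive, and $\|a^{(n)}b^{(n)}-(ab)^{(n)}\|\to0$. So $x_{ij}(a)\mapsto(e_{ij}(a^{(n)}))_n$ respects the Steinberg relations modulo $\mathcal N$. By \eqref{word}, for large $n$,
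\[U=Y_n\,w_1^{(n)}\cdots w_s^{(n)}w_0^{(n)}\quad\text{with }(Y_n)\in\mathcal N .\]
Each of $w_1^{(n)},\dots,w_s^{(n)}$ tends to $I$. So for large $n$ all initial subproducts lie within $O(\varepsilon)$ of $I$.
\end{proof}

\section{A class in $K_2$}

Let $P,Q$ be square matrices over $t\R$ with $P\equiv Q\pmod{t^m}$ and $\det(I-P)=\det(I-Q)$. Let $\varphi:M_P\to M_Q$ be a module isomorphism. We add zero rows and columns to $P$ and $Q$ freely. A pair $U,V\in E(\R)$ \emph{represents} $\varphi$ if
\[U(I-P)V=I-Q\quad\text{and}\quad\varphi(x)=xV.\]

There is always such a pair with $V\in E(t^m\R)$. Identify the modules by $\varphi$, and let $a,b$ be the two columns of generators. As $t$ acts invertibly, the steps $(a,0)\to(a,b)\to(b,b)\to(b,0)$ can be made by block elementary matrices over $t^m\R$. This gives $V$. The rows of $(I-P)V$ and of $I-Q$ are bases of the same relation module. This gives $U$, and $\det U=1$.

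Put $G=I-P$. It is invertible over $\R_m$, so it acts on $\St(\R_m)$ by conjugation. Lift $U,V$ to $\widetilde U,\widetilde V\in\St(\R)$. Since $UGVG^{-1}=I$ over $\R_m$, we may define
\[\kappa_m(\varphi)=\widetilde U\cdot{}^G\widetilde V\ \in\ \mathcal K_m:=K_2(\R_m)/\operatorname{im}K_2(\R).\]

\begin{lemma}\label{kappa}\hfill
\begin{enumerate}[\upshape(1)]
\item $\kappa_m(\varphi)$ depends only on $\varphi$, and is additive under composition.
\item It is unchanged if we apply to $I-P$ and $I-Q$ two sequences of elementary operations which agree modulo $t^m$.
\item If $\kappa_m(\varphi)=0$ and $V\in E(\R,t^m)$, then $U\in E(\R,t^m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Additivity and (2) follow from the definition, since $K_2$ is central. For independence, let $(U,V)$ represent the identity of $M_P$. Then $V=I+YG$ for some $Y$, and in block form
\[V\oplus I=e_{12}(I)\,e_{21}(YG)\,e_{12}(-V^{-1})\,e_{21}(-VYG)\,(I\oplus V).\]
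Conjugation by $G\oplus I$ sends $x_{12}(X)$ to $x_{12}(GX)$ and $x_{21}(XG)$ to $x_{21}(X)$, and it fixes the generators in the second block. (Write each as a commutator using a third block. Commutators do not depend on lifts.) So ${}^G\widetilde V$ is the image of a word over $\R$ with value $U^{-1}$, and the class is zero.

In (3), both lifts can be chosen in the kernel of $\St(\R)\to\St(\R_m)$. This kernel is normally generated by the $x_{ij}(t^m\R)$.
\end{proof}

\begin{lemma}\label{gyr}
Let $2\le n\le m$. Suppose that, modulo $t^{m+1}$, row and column $z$ of $P$ vanish except for $P_{zz}=t^n$. Then the delay at $z$ has a class $\gamma_n\in\mathcal K_m$ which does not depend on $P$. The classes $\gamma_2,\dots,\gamma_m$ generate $\mathcal K_m$, and $n\gamma_n=0$.
\end{lemma}
\begin{proof}
Give $z$ the index $1$ and a new isolated vertex the index $2$. Let $*$ denote the other indices. Write $P_{11}=ta$, $P_{1*}=tb$, $P_{*1}=c$, and put $w=e_{12}(1)e_{21}(-1)e_{12}(1)$. Multiplying out shows that the delay is represented by
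\[U=w\,e_{21}(a)\,e_{*1}(c)\,e_{12}(-t),\qquad V=e_{21}(-a)\,e_{2*}(-b)\,e_{12}(t)\,w^{-1}.\]
Modulo $t^m$ we have $a=t^{n-1}$, $b=0$ and $c=0$, and the $*$-block of $G$ acts trivially on these words. So the class depends only on $n$.

Over $\R_n$ all of $G$ acts trivially on them, and $\gamma_n$ maps to $[x_{21}(t^{n-1}),x_{12}(-t)]$. Since $\mathcal K_1=0$, (K3) shows that the $\gamma_n$ generate. Finally, $n$ delays of $P=(t^n)$ induce the identity.
\end{proof}

\begin{lemma}\label{compare}
Let $m>n_0$, and let $P,Q$ be presentations with $P\equiv Q\pmod{t^{2m}}$. Let $\pi$ be the evident bijection between their points of period at most $n_0$. If $\delta_n(\varphi,\pi)=0$ for $n\le n_0$, then $\kappa_{2m}(\varphi)$ is a combination of the $\gamma_n$ with $n>n_0$.
\end{lemma}
\begin{proof}
Linearize a matrix over $t\R$ by replacing each term $xt^a$, up to a fixed large degree, by a separate path of length $a$ whose first edge has weight $x$. If the coefficients of degree less than $m$ are nonnegative, then the points of period at most $n_0$ still make sense. So do the defects $\delta_n$ for $n\le n_0$.

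We claim that multiplying by $e_{ij}(t^a)$, with $a\ge m$, has defect zero. On the right, this operation passes from $P_0+t^aE_{ij}$ to $P_0+t^aP_0E_{ij}$. The two linearizations are joined as follows:
\begin{itemize}
\item[$\circ$] separate a path of weight $1$ for the term $t^a$;
\item[$\circ$] out-split $i$ at this path, and continue backwards along all paths entering $i$;
\item[$\circ$] in-split forwards along the separated path;
\item[$\circ$] amalgamate parallel paths of equal length.
\end{itemize}
Paths of weight zero are added or removed as sources. On the left we use the transposed chain, after sliding the weights to the last edges by elementary equivalences with one diagonal factor.

In both cases the entries of the chain are polynomials over $\N$ in the coefficients of $P_0$. By the congruence property in Theorem~\ref{krw}, we may replace the coefficients of degree at least $m$ by congruent nonnegative ones. The operation is then an expansion which fixes the short orbits. This proves the claim.

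The same congruence argument gives $\sgc_n(R\oplus I,S\oplus B)=\sgc_n(R,S)$ for $B\ge0$, with the vertices of $B$ numbered last. So adding an identity summand does not change defects.

Now write $\kappa_{2m}(\varphi)=-\sum j_n\gamma_n$. Let $\gamma$ be the automorphism of the module of $\operatorname{diag}(t^2,\dots,t^{2m})$ which delays the loop $t^n$ exactly $j_n$ times. Then $\kappa_{2m}(\varphi\oplus\gamma)=0$. By Lemma~\ref{kappa}(3) and (K1), $\varphi\oplus\gamma$ is represented by a pair in $E(t^m\R)$. The claim gives, for $n\le n_0$,
\[0=\delta_n(\varphi\oplus\gamma,\pi\oplus\mathrm{id})=\delta_n(\varphi,\pi)\pm j_n=\pm j_n\quad\text{in }\Z/n.\]
Here we used that $\gamma$ is induced by rotating the cycles. Hence $j_n\gamma_n=0$ for $n\le n_0$.
\end{proof}

\section{A single component}\label{prim}

\begin{theorem}\label{primitive}
Let $A,B$ be primitive, and let $\varphi:M_A\to M_B$ be an order isomorphism with $\ob(\varphi)=0$. Then $\varphi$ is induced by a conjugacy.
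\end{theorem}

Choose $n_0\ge1$ such that $X_A$ has orbits of every length above $n_0$, and choose $\pi$ with all $\delta_n(\varphi,\pi)=0$. We shall change the presentations of both shifts by conjugacies, carrying $\varphi$ and $\pi$ along. The determinants $\det(I-P)$ on the two sides agree, since the modules are isomorphic.

\begin{lemma}\label{marker}
The two shifts have primitive presentations $P,Q$, each of the form $\mt0rcZ$ with first vertex $u$, such that:
\begin{enumerate}[\upshape(1)]
\item $\varphi[u]=[u]$;
\item the first return series $f=r(I-Z)^{-1}c$ is the same for both, and is divisible by $t^{n_0+1}$;
\item the blocks $Z$ are primitive and have orbits of every length above $n_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $(P,v)$ \emph{good} if $P$ and the block $Z$ obtained by deleting $v$ are both primitive. Good pairs exist. Indeed, some higher block graph has a proper primitive subgraph, and we take a maximal one. The graph is obtained from it by adding a single path. In the $2$-block graph, merge the edges of this path into one vertex $v$.

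Let $(P,v)$ be good, with $P=\mt{f_0}{r_0}cZ$. Let $y=(y_v,y_Z)\ge0$ be a nonzero polynomial row. For large $L$ put $x=r_0-t^{L+1}y_Z$. Since $Z$ has positive entropy,
\[x(I-Z)^{-1}\ge\tfrac12r_0(I-Z)^{-1}.\]
Let $q$ be the truncation of the left side at a very large degree $L'$. Then $qc\ge t^{L+1}y_v$. By Lemmas~\ref{block} and~\ref{trunc}, we may replace row $v$ by
\[(f_0+qc,\ t^{L+1}y_Z+x^{[L']}).\]
This does not change column $v$ of $(I-P)^{-1}$. Subdivide the part $t^{L+1}y$ of the new row by a vertex $u$ with row $t^Ly$. We obtain a good pair $(P',u)$ with
\begin{equation}\label{green}
[u]=t^L[y],\qquad(I-P')^{-1}_{uu}=1+t^{L+1}y(I-P)^{-1}e_v .
\end{equation}

A column $y$ defines a homomorphism $M_P\to\Q(t)/\Z[t^{\pm1}]$ by $x\mapsto x(I-P)^{-1}y$. For a nonzero column $y\ge0$, the transposed construction gives a good pair $(P',w)$ in which $e_w$ defines the same homomorphism as $t^Ly$.

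Now start with good pairs for both shifts. If a matrix $Y$ over $\R$ represents $\varphi$, then $(I-P)Y=Y'(I-Q)$ for some $Y'$. The columns $Y'e_v$ for $P$ and $e_v$ for $Q$ define homomorphisms which correspond under $\varphi$. Comparing residues at $1/\lambda$ shows that Lemma~\ref{trunc} applies to $Y'e_v$, so we may replace it by a nonnegative column. Apply the transposed construction on both sides with the same $L$. We may thus assume that the two columns $e_v$ correspond.

Take nonzero nonnegative rows $y_P,y_Q$ with $\varphi[y_P]=[y_Q]$. The series $y_P(I-P)^{-1}e_v$ and $y_Q(I-Q)^{-1}e_v$ differ by a polynomial. They become equal when both rows are replaced by $y^{[L']}$ with $L'$ large. Apply the first construction to these rows with the same $L$. Then \eqref{green} gives (1) and the equality of the two series $1/(1-f)$.

For large $L$, the complement of $u$ contains all orbits of length at most $L$, as well as a fixed primitive subgraph. This gives the remaining assertions.
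\end{proof}

\begin{proof}[Proof of Theorem~\ref{primitive}]
Start with the presentations of Lemma~\ref{marker}. Their blocks $Z$ have the same determinant $\det(I-P)/(1-f)$. So they have the same entropy $\log\beta$, with $1<\beta<\lambda$. The coefficients of $f$ are asymptotic to a positive multiple of $\beta^n$, and $f(1/\lambda)=1$.

Choose a primitive truncation $g$ of $f$, and let $g(\rho)=1$. We take $g$ so long that $1/\lambda<\rho<1/\beta$ and $1/\lambda$ is the only zero of $1-f$ in $|t|\le\rho$. Fix $\rho<\rho_0<1/\beta$ and a monomial $t^e\le f-g$. Norms are taken at $\rho$.

Let $p_n$ be the number of points of period $n$ in $X_Z$. Fix a large integer $n_1\ge n_0$, as specified in Step 1. Then let $N\to\infty$, and put
\[h=\lfloor\sqrt N\rfloor,\qquad m=8h.\]
A quantity is \emph{tiny} if it is $O(\theta^N)$ for some $\theta<1$. We write $\operatorname{poly}$ for a bound which is polynomial in $N$. Call $[h-n_1,h+n_1]$ the \emph{window}.

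\smallskip
\emph{Step 1. Diagonalizing $Z$.} Call the present vertices of $Z$ \emph{old}. They form a set $S_1$ for $P$ and a set $S_2$ for $Q$. In increasing order of degree, up to the top of the window, expand the edges from $u$ to $Z$ forwards and those from $Z$ to $u$ backwards. In each degree of the window, spare $N^3$ edges to and from each old vertex. This is possible because the number available is of order $\beta^h$.

We now treat the degrees $n=1,\dots,N-1$ on both sides together. At the start of stage $n$, the old rows of $Z$ are divisible by $t^n$. The vertices created so far form a triangular block, whose diagonal entries $m_zt^{n_z}$ are the same on both sides.

Expand forwards all edges of degree $n$ in the old rows of $Z$, except the loops. If $\ell_n$ loops of degree $n$ remain at old vertices, then
\[\det(I-Z)\equiv(1-\ell_nt^n)\prod_z(1-m_zt^{n_z})\pmod{t^{n+1}}.\]
So $\ell_n$ is the same on both sides. Divide these loops into groups, each group lying at one vertex, with the same list of sizes on both sides. For $n\le n_1$ use singletons only. For $n>n_1$ use at most $n+|S_1|+|S_2|$ groups, at least $n$ of them singletons.

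For each group, in-split its vertex. Redirect to the new vertex the loops of the group, together with one edge from $u$ of each degree in the window. Then expand forwards the edges of degree $n$ from old vertices to new ones. This completes stage $n$.

We must check that $\ell_n\ge n$ for $n>n_1$. Taking logarithmic derivatives above gives
\[p_n=n\ell_n+\sum_{n_z\mid n,\ n_z<n}n_zm_z^{n/n_z}.\]
For $n\le n_1$ this says that $\ell_n$ is the number of orbits of length $n$ in $X_Z$. For $n>n_1$ it gives $n\ell_n\le2\beta^n$, since $p_n/\beta^n\to1$. The terms with $n_z\le n_1$ sum to $O(\beta^{n/2})$, uniformly in $n_1$. The terms with $n_z=d>n_1$ sum to at most
\[d\,\ell_d^{\,n/d}\le2(2/n_1)^{n/d-1}\beta^n.\]
So for large $n_1$ we have $\beta^n/2\le n\ell_n\le2\beta^n$, and hence $\ell_n\ge n$, for all $n>n_1$. In particular $\|m_zt^{n_z}\|\le\beta\rho<1$ for all $z$.

After the last stage, $Z$ is triangular modulo $t^N$. Expand forwards its remaining off-diagonal edges of degree less than $N$. By further in-splittings of old vertices, redirecting only window edges, create a copy of $S_2$ in $P$ and a copy of $S_1$ in $Q$.

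The two presentations now have the same vertex set, of size $O(N^2)$, containing $S_1$ and $S_2$ as disjoint subsets. Both blocks $Z$ are congruent modulo $t^N$ to the same diagonal matrix $\Delta$. Every vertex of $Z$ has edges to and from $u$ in every degree of the window.

The orbits of length at most $n_0$ are single loops at distinct vertices, and we match these vertices according to $\pi$. After fewer than $n_0$ delays at each of them in $Q$, the map $\pi$ is the evident bijection on these orbits.

\smallskip
\emph{Step 2. Killing the class in $K_2$.} If we expand away all edges of degree less than $N/2$ between $u$ and $Z$, both matrices become congruent to $\operatorname{diag}(f,\Delta)$ to order $\lfloor N/2\rfloor$. Let $\kappa\in\mathcal K_{2m}$ be the class of $\varphi$ for this pair. Any other block operations which clear $r$ and $c$ modulo $t^{2m}$ agree with these modulo $t^{2m}$, so they give the same class. By Lemma~\ref{compare},
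\[\kappa=-\sum_{n_0<n\le2m}j_n\gamma_n,\qquad0\le j_n<n.\]

A delay conjugates clearing operations into clearing operations. So, by Lemma~\ref{gyr}, a delay in $Q$ at a single loop of degree $n$ adds $\gamma_n$ to $\kappa$. For $n_0<n\le n_1$ there is such a loop by Lemma~\ref{marker}(3), and we delay it $j_n$ times. For $n>n_1$ we delay $j_n$ such loops once each. Now $\kappa=0$. No vertex has been delayed more than $n_1$ times, so each still has edges of degree $h$ to and from $u$.

\smallskip
\emph{Step 3. Making the presentations close.} Expand away the edges of degree less than $N/2$ between $u$ and $Z$, sparing one edge of degree $h$ to and from each vertex. The series $f$ has not changed, so the entries at $(u,u)$ also agree to order $\lfloor N/2\rfloor$. They dominate $g+t^e+t^{2h}$.

Subdivide one loop $t^{2h}$ in the middle by a vertex $s$. Then route all edges leaving $u$, except $g$ and the edges of degree $h$ to other vertices, through a new vertex $o$ with $P_{uo}=t$. Let $J$ be the set of vertices other than $u$. We now have:
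\begin{itemize}
\item[$\circ$] $P\equiv Q$ to order $\lfloor N/2\rfloor-1$, and to that order both $J$-blocks are $\Delta\oplus0$;
\item[$\circ$] both first rows equal $(g,t^h,\dots,t^h,t)$;
\item[$\circ$] each vertex of $J$ has an edge to $u$ of degree at most $h$;
\item[$\circ$] $\kappa_{2m}(\varphi)=0$, by Lemma~\ref{kappa}(2).
\end{itemize}

We claim that all entries have bounded value at $\rho_0$. After the initial expansions of Step 1, the column $\xi=(I-Z(\rho_0))^{-1}(c(\rho_0)+\mathbf 1)\ge\mathbf 1$ is bounded, and $Z(\rho_0)\xi+c(\rho_0)\le\xi$. Forward expansions inside $Z$ preserve this inequality. So do in-splittings, with $\xi_z=\xi_v$. Delays rescale it by bounded factors.

Forward expansions from $u$ decrease $r(I-Z)^{-1}$, which dominates $r$. The other moves in Steps 1 and 2 keep $r(\rho_0)\xi$. Backward expansions into $u$ subtract their total multiplier from $(I-Z)^{-1}c$, which dominates $c$. The loops at $u$ are part of $f$. This proves the claim, and it bounds the backward multipliers too.

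It follows that $\|P\|,\|Q\|\le\operatorname{poly}$ and that $\|P-Q\|$ is tiny. The $J$-blocks $P_J,Q_J$ differ from $\Delta\oplus0$ by tiny matrices. So $(I-P_J)^{-1}$ and $(I-Q_J)^{-1}$ have norm at most $\operatorname{poly}$.

\smallskip
\emph{Step 4. A representative of $\varphi$ near the identity.} Identify the two modules by $\varphi$. Let $a_i$ and $b_i$ be the generators for $P$ and $Q$. Then $a_u=b_u$ and $a_s=b_s=t^ha_u$. Normalize $\tau(a_u)=1$. The column $(\tau(a_j))_{j\in J}$ is the value of $(I-P_J)^{-1}c$ at $1/\lambda$, and similarly for $Q$. Hence each $\tau(a_j-b_j)$ is tiny.

We claim that an element $x$ with $\tau(x)$ tiny is a combination of the $a_j$, $j\in S_1\cup\{s\}$, with tiny coefficients in $\R$. Let $P_0$ be the fixed presentation from Lemma~\ref{marker}. Represent $t^{-h}x$ in it by a row $x_0$ over $\R$, and put $\varepsilon=\tau(x_0)$, which is tiny. The row
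\[y=(x_0-\varepsilon e_u)(I-P_0)^{-1}\]
has no pole in $|t|\le\rho$. Its $n$th coefficient lies within $O(\min(1,|\varepsilon|\lambda^n))$ of an integer vector. Choose $0<\vartheta<1$ with $\lambda^\vartheta\rho<1$. Rounding the coefficients changes $y$ by $O(|\varepsilon|^\vartheta)$ in norm. Truncating far out, we obtain a row $y'$ over $\R$ with $y-y'$ tiny. Then
\[x_0-y'(I-P_0)=\varepsilon e_u+(y-y')(I-P_0)\]
is a tiny representative of $t^{-h}x$. The generators of $P_0$ are $a_u$ and the elements $a_v+q_va_u$, $v\in S_1$, where the backward multipliers $q_v$ are bounded. Multiplying by $t^h$ proves the claim. The same holds for the $b_j$ with $j\in S_2\cup\{s\}$.

We can now pass from $a$ to $b$ in three steps. First change the generators outside $S_1\cup\{u,s,o\}$, using those in $S_1\cup\{s\}$. Next change those in $S_1$, using those in $S_2\cup\{s\}$. Finally use the common first row, which gives
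\[a_o=b_o-t^{h-1}\sum_{j\in J\setminus\{o\}}(a_j-b_j).\]
Thus $a=Vb$, where $V=1\oplus V_J$ and $V_J$ is a product of three block elementary matrices with tiny entries. These entries are divisible by $t^{2m}$. Moreover, $(I-P)V$ has the same first row as $I-Q$. Therefore
\[U(I-P)V=I-Q,\qquad U=\mt10pI(1\oplus U_J),\qquad\det U=1.\]

We have $U^{-1}-I=\big((I-P)V-(I-Q)\big)(I-Q)^{-1}$. Since $(1-\lambda t)/(1-f)\in\W_{\mathbb R}$, block inversion gives $\|(1-\lambda t)(I-Q)^{-1}\|\le\operatorname{poly}$. Also $\|(1-\lambda t)Y\|\ge(\lambda\rho-1)\|Y\|$ for every polynomial matrix $Y$. So $U^{-1}-I$ is tiny, and hence so is $U-I$. By Lemma~\ref{kappa}(3) and (K1), $U_J\in E_{|J|}(t^m\R)$.

\smallskip
\emph{Step 5. The conjugacy.} Apply Proposition~\ref{small} to $V_J$ and to the transpose of $U_J$. Here $\delta\le\operatorname{poly}\cdot\rho^{4h}\le\rho^{3h}$. We obtain a chain of elementary operations within $J$, passing through matrices
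\[I-T=(1\oplus U')(I-P)(1\oplus V'),\qquad\|U'-I\|,\ \|V'-I\|\le\rho^{3h}.\]
We show that each $T$ is admissible. The entries of $r(\rho)$ and $c(\rho)$ for $P$ are at least $\rho^h$, and they change by at most $\operatorname{poly}\cdot\rho^{3h}$. So they remain positive.

Next, $I-F(T)=U'(I-F(P))V'$. Since $U',V'\equiv I\pmod{t^{3h}}$, the series $F(T)$ agrees with $F(P)\ge0$ below degree $3h$. The $n$th coefficient of $1/(1-g)$ is asymptotic to a positive multiple of $\rho^{-n}$. So the $n$th coefficient of each entry of $F(P)$ is at most $\operatorname{poly}\cdot\rho^{-n}$. For $n\ge3h$ it is at least a fixed positive multiple of $\rho^{2h-n}$. In $F(T)$ this coefficient has changed by at most $\operatorname{poly}\cdot\rho^{3h-n}$. Hence $F(T)\ge0$ for large $N$.

The remaining factor $\mt10pI$ adds multiples of row $u$ to other rows. This changes none of $F(T)$, $r(\rho)$ and $c(\rho)$. So $P$ and $Q$ are joined by an admissible chain which induces $\varphi$, and Lemma~\ref{reserve} completes the proof.
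\end{proof}

\section{Classification and decidability}

\subsection{Complete classification}

\begin{proof}[Proof of Theorem~\ref{main}]
Theorems~\ref{primitive} and~\ref{reduction} give $(3)\Rightarrow(2)$, and we have noted that $(2)\Rightarrow(1)$. Suppose an equivalence induces $\varphi$ and $\varphi[\LL_K(E)]=[\LL_K(F)]$. Then it sends $\LL_K(E)$ to a module isomorphic to $\LL_K(F)$. Taking endomorphism rings gives a graded isomorphism which induces $\varphi$.

For $(1)\Rightarrow(3)$ we follow Bilich and Dor-On \cite[\S3]{BD}. An equivalence passes to graded subquotients and to full corners. So we may assume that $E$ and $F$ are strongly connected, with matrices $A$ and $B$. The order unit $\varphi[\LL_K(E)]$ equals $t^k\sum m_v[v]$ for some $k$, with all $m_v>0$. Hence we may identify $\LL_K(E)$ with the graded endomorphism algebra of $\bigoplus_v(v\LL_K(F))^{m_v}$.

Let $P_r$ be the span of the $\mu\nu^*$, where $\mu,\nu$ are paths of length $r$ in $E$. Let $Q_n$ consist of the matrices with entries in the corresponding span for $F$. For a finite-dimensional subalgebra $D\supseteq P_0$ of degree zero, put
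\[\widehat D=\sum_{e,f\in E^1}eDf^*=\{x:e^*xf\in D\text{ for all }e,f\in E^1\}.\]
This algebra is Morita equivalent to $D$, compatibly with restriction of scalars, and $\widehat P_r=P_{r+1}$.

Choose $n$ so large that $P_0\subseteq Q_n$ and the entries of each edge of $E$ are combinations of $\mu\nu^*$ with $|\mu|=n+1$, $|\nu|=n$. Then $\widehat Q_n=Q_{n+1}$, and the Morita equivalence preserves the labelling of simple modules by vertices of $F$. For $D_r=Q_n\cap P_r$ we have
\[D_r\subseteq D_{r+1}\subseteq Q_{n+1}\cap P_{r+1}=\widehat D_r .\]
Let $R_r$ and $S_r$ be the matrices of Jordan--H\"older multiplicities for restriction along these two inclusions. The matrix $A_r$ of $D_r\subseteq\widehat D_r$ satisfies $A_r=R_rS_r$ and $A_{r+1}=S_rR_r$. We have $A_0=A$. For large $r$ we have $D_r=Q_n$, and so $A_r=B$.

The product $R_0\cdots R_{r-1}$ is the matrix of the inclusion $P_0\subseteq Q_n$. It therefore represents $\varphi$, up to a power of $t$. So $\varphi$ is induced by a conjugacy, and $\ob(\varphi)=0$ by Theorem~\ref{krw}.
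\end{proof}

\begin{corollary}
Graded isomorphism and graded Morita equivalence of Leavitt path algebras of finite graphs do not depend on the field. At most $\prod_C|\OO(C)|$ graded isomorphism classes of such algebras share the pointed ordered module $K_0^{\gr}(\LL_K(E))$.
\end{corollary}
\begin{proof}
Condition (3) of Theorem~\ref{main} does not involve $K$. If two isomorphisms $\varphi_1,\varphi_2$ out of $M_E$ have the same classes, then $\varphi_2\varphi_1^{-1}$ satisfies (3).
\end{proof}

\begin{example}
Suppose a component $C$ has a vertex carrying a loop and another cycle of length at most two. Then $X_C$ has orbits of every length, so $\OO(C)=0$. The Graded Classification Conjecture therefore holds for every finite graph whose components are of this kind or are cycles, however they are connected. This includes the polycephaly graphs of \cite{H1} and the finite graphs with disjoint cycles.
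\end{example}

\begin{example}
Let $C$ consist of cycles of lengths $3$ and $4$ with one common vertex. Its orbit lengths are $3$, $4$ and the numbers $3a+4b$ with $a,b\ge1$. Each length up to $12$ occurs at most once, so
\[\OO(C)=\Z/2\oplus\Z/5\oplus\Z/6\oplus\Z/8\oplus\Z/9\oplus\Z/12 .\]
The counterexample in \cite{KR4} has no orbits of length $1$ or $2$, and it is detected by the corresponding factor $\Z/2$.
\end{example}

\subsection{The algorithms}
We use two results of Grunewald and Segal \cite{GS}. For an explicitly given $S$-arithmetic subgroup of a reductive group over a number field, one can compute a finite generating set. One can also decide whether two vectors of a rational representation lie in the same orbit.

\begin{lemma}\label{arith}
Let $Z=\Z[s^{\pm1}]/(d)$, where $d\in\Z[s]$ and $d(0)=1$. Let $\Lambda$ be an explicitly given $Z$-algebra, finitely generated as a module and torsion-free as a group. Then one can
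\begin{enumerate}[\upshape(a)]
\item decide whether two idempotents of $\Lambda$ are conjugate;
\item decide whether a coset $a+L$ of a one-sided ideal contains a unit;
\item for any $q\ge1$, find finitely many units which, together with the $q$th powers, generate $\Lambda^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathfrak n$ be the intersection of $\Lambda$ with the radical of $\Lambda_\Q$. Units and conjugacy of idempotents lift modulo $\mathfrak n$. The group $1+\mathfrak n$ is filtered by finitely generated $Z$-modules, and these are finite modulo $q$. So we may assume that $\Lambda_\Q$ is semisimple.

In each simple factor, $s$ generates a number field, and the integral closure of $\Z[s^{\pm1}]$ in that field is a ring of $S$-integers. Let $\Lambda'$ be the product of the orders which $\Lambda$ generates over these rings. It contains $\Lambda$ with finite index, and $\Lambda'^\times$ is a product of $S$-arithmetic subgroups of reductive groups.

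Say $L$ is a left ideal. Choose an integer $k\ge1$ with $k\Lambda'\subseteq\Lambda$ and $k(\Lambda'\cap L_\Q)\subseteq L$. The congruence subgroup $\Gamma\subseteq\Lambda'^\times$ of level $k$ is again such a product, and it has finite index in $\Lambda^\times$. From generators of $\Lambda'^\times$ we compute generators of $\Lambda^\times$ and representatives $g$ of the cosets $\Gamma g$. This gives (c), and it turns (a) into finitely many orbit problems for $\Gamma$.

For (b), a unit in $\Gamma g$ lies in $a+L$ if and only if it lies in $a+L_\Q$ and $g-a\in L+k\Lambda'$. So (b) also consists of finitely many orbit problems, in $\Lambda_\Q/L_\Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decide}]
First suppose there are no sinks. By Theorems~\ref{main}, \ref{reduction} and~\ref{primitive}, both (2) and (3) ask whether some order isomorphism $M_E\to M_F$ has all its classes zero.

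Let $p$ be a common multiple of the periods of the components, and put $s=t^p$. The order ideals of $M_E$ form a computable finite lattice of $\Z[s^{\pm1}]$-submodules. Its simple subquotients correspond to the cyclic classes of the components.

We claim that a module isomorphism which matches the order ideals, and which is positive on each simple subquotient, is an order isomorphism. Let $x\neq0$, and let $I$ be the smallest order ideal containing $x$. Then $x\ge0$ if and only if $x$ is an order unit of $I$. This holds if and only if every extreme state of $I$ is positive at $x$ \cite{Go}.

The states of $I$ form a finite-dimensional simplex. So the extreme ones are nonnegative eigenvectors of a power of the adjacency matrix. By the Frobenius--Victory theorem \cite{Sch}, they correspond to the classes $C$ in $I$ whose spectral radius exceeds that of every other class in $I$ with access to $C$. The state belonging to $C$ is the unique eigenfunctional which vanishes on the classes without access to $C$ and extends the state of $C$. Our isomorphism preserves this description, and the claim follows.

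Fix one of the finitely many isomorphisms $I\mapsto I'$ between the two lattices. Apply Lemma~\ref{arith}(a) to the two projections in the ring of those module endomorphisms of $M_E\oplus M_F$ which preserve every $I\oplus I'$. This decides whether some module isomorphism $\varphi_0$ induces the lattice isomorphism. If so, we find one by search. All others are $\varphi_0\gamma$ with $\gamma\in\Lambda^\times$, where $\Lambda$ is the ring of module endomorphisms of $M_E$ preserving every order ideal.

On each simple subquotient an isomorphism is either positive or negative. These signs and the classes $\ob$ define a homomorphism from $\Lambda^\times$ to a finite abelian group. It is computable, by searching for chains over $\Z$ as in Theorem~\ref{krw}. Lemma~\ref{arith}(c) computes its image. So we can decide whether some $\varphi_0\gamma$ has all signs positive and all classes zero. This proves (2) and (3).

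For (1), let $\overline M_E$ be the quotient of $M_E$ by the submodule generated by the sinks. It is the dimension module of the graph obtained by deleting sinks repeatedly, which has the same components. Let $\psi_E:M_E\to\bigoplus_{\text{sinks}}\Q(t)$ send $[v]$ to the generating functions of the paths from $v$ to the sinks. Let $\overline\psi_E$ be the induced map on $\overline M_E$, with values modulo Laurent polynomials.

Then $M_E$ is the module of pairs $(\bar x,y)$ with $y\equiv\overline\psi_E(\bar x)$. Expanding a representative shows that such a pair is positive exactly when $\bar x\ge0$ and the Laurent series $y$ are nonnegative.

An order isomorphism sends each sink to $t^k$ times a sink. Each coordinate of $\psi_E[\LL_K(E)]$ is a power series with constant term $1$, so $k=0$ if the unit is preserved. Fix a bijection of the sinks under which $\psi_E[\LL_K(E)]=\psi_F[\LL_K(F)]$. The pointed order isomorphisms inducing it correspond to the order isomorphisms $\bar\varphi:\overline M_E\to\overline M_F$ with
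\[\bar\varphi[\LL_K(E)]=[\LL_K(F)],\qquad\overline\psi_F\,\bar\varphi=\overline\psi_E .\]

Write $\bar\varphi=\varphi_0\gamma$ as before. The solutions $\gamma\in\Lambda$ of the first equation, if there are any, form a coset of a left ideal $L$. Lemma~\ref{arith}(b) decides whether this coset contains a unit. If it does, we absorb that unit into $\varphi_0$. The remaining freedom is the group of units with first coordinate $1$ in the unitization $Z\oplus L$.

In this ring, the second equation and the condition on the first coordinate define a coset of a right ideal $L'$, or the empty set. Apply (b) again. We are left with the group of units with first coordinate $1$ in $Z\oplus L'$, which is a direct factor of $(Z\oplus L')^\times$. By (c) we compute its image under the signs and the classes $\ob$. Theorem~\ref{main} now decides whether the algebras are graded isomorphic.
\end{proof}

\end{document}
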